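\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\what}{\widehat}
\newcommand{\ol}{\overline}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Hulls of Nonrectifiable Arcs and Curves]{Polynomial Hulls of\\ Nonrectifiable Arcs and Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp bound on the length of an arc, measured at scale $\eps$, that forces the arc to be polynomially convex. If this length is $o(\log^*(1/\eps))$, where $\log^*$ is the iterated logarithm, then arcs are polynomially convex and hulls of simple closed curves are analytic. Both conclusions fail if it is only $O(\log^*(1/\eps))$.
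\end{abstract}
\maketitle

\section{The Results}

Our principal result weakens the hypothesis of rectifiability in the classical theorems on hulls of arcs and curves.

\begin{theorem}\label{main}
Let $X$ be an arc or a simple closed curve in $\C^n$, $n\ge2$, such that
\begin{equation}\label{cond}
\liminf_{\eps\to0}\ \frac{L(X,\eps)}{\log^*(1/\eps)}=0.
\end{equation}
If $X$ is an arc, then $X$ is polynomially convex and $\mathcal P(X)=\mathcal C(X)$. If $X$ is a simple closed curve, then $\what X\sm X$ is empty or is a purely one-dimensional analytic subvariety of $\C^n\sm X$.
\end{theorem}

Here $L(X,\eps)$, the \emph{length of $X$ at scale $\eps$}, is $\eps$ times the least number of closed balls of radius $\eps$ that cover $X$. It is bounded when $X$ is a rectifiable curve. The \emph{iterated logarithm} $\log^*t$ is the number of times the logarithm must be applied to $t$ to reach a number at most $1$. We write $\exp_j$ for the $j$-fold iterate of the exponential, $\what X$ for the polynomial hull of $X$, and $\mathcal P(X)$ for the closure of the polynomials in the algebra $\mathcal C(X)$ of continuous functions.

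Although $\log^*$ grows more slowly than every fixed iterate of the logarithm, condition (\ref{cond}) is best possible.

\begin{theorem}\label{example}
There is an arc $\lambda$ in $\C^2$ whose polynomial hull contains an open ball and that satisfies
$$L(\lambda,\eps)=O(\log^*(1/\eps)).$$
It lies in a simple closed curve that satisfies the same estimate, and it has a parametrization with modulus of continuity $O\bigl(t(\log^*(1/t))^2\bigr)$.
\end{theorem}

A dilation makes the implied constant as small as we please, so the $0$ in (\ref{cond}) cannot be replaced by any positive number.

The theory of hulls of curves is due to Wermer \cite{We2} for real-analytic curves, to Bishop \cite{Bi} and Stolzenberg \cite{St2} for smooth curves, and to Alexander \cite{Al} for rectifiable ones. Lawrence \cite{La} and Dinh \cite{Di} made further advances for sets of finite length. Izzo and Stout \cite{IS} treated arcs and curves that are locally rectifiable off a polynomially convex subset. Theorem~\ref{main} applies to arcs that have no rectifiable subarc, for example to those obtained by carrying out von Koch's construction at a sufficiently sparse sequence of scales.

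In the other direction, Wermer \cite{We1} and Rudin \cite{Ru} constructed arcs that are not polynomially convex, and Vitushkin \cite{Vi} constructed a Cantor set whose hull has interior; see also J\"oricke \cite{Jo}. We know of no earlier example of such an arc that is H\"older continuous with exponent close to one.

A path with modulus of continuity $\omega$ has length $O(\omega(t)/t)$ at scale $\omega(t)$. The two theorems therefore give the following.

\begin{corollary}
Finitely many functions on $[0,1]$ that separate points generate the uniform algebra $\mathcal C([0,1])$ if their moduli of continuity are $o(t\log^*(1/t))$. They need not do so if they are H\"older continuous of every order less than one, or even if their moduli of continuity are $O(t\log\log\cdots\log(1/t))$ for every number of logarithms.
\end{corollary}

We have not determined the exact threshold for moduli of continuity. It lies between $t\log^*(1/t)$ and $t(\log^*(1/t))^2$.

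Theorem~\ref{main} will be deduced from a result in two variables.

\begin{theorem}\label{twodim}
Let $X$ be a compact subset of a continuum $\Gamma\subset\C^2$ that satisfies {\rm(\ref{cond})}. If $\check H^1(X;\Z)=0$, then $X$ is polynomially convex. If $\check H^1(X;\Z)\cong\Z$, then $\what X\sm X$ is empty or is a purely one-dimensional analytic subvariety of $\C^2\sm X$.
\end{theorem}

The main step is to show that the fibers of the hull are extremely thin. For $W\subset\C^2$ put $W_\zeta=\{w:(\zeta,w)\in W\}$. For a compact set $E\subset\C$ put
$$D_k(E)=\max\Bigl\{\,\prod_{a<b}|w_a-w_b|:\ w_1,\dots,w_k\in E\Bigr\},$$
with $D_k(\emptyset)=0$.

\begin{theorem}\label{thin}
Let $X$ be a compact subset of a continuum $\Gamma$ that satisfies {\rm(\ref{cond})} and lies in the ball of radius $1/10$ about the origin of $\C^2$. Then there is a sequence $k_l\to\infty$ with the following property. Every nonempty open subset of $\C$ contains a square $Q$ such that, for all large $l$,
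$$D_{k_l}(\what X_\zeta)\le\exp\bigl(-\exp(k_l^{4/3})\bigr)\qquad(\zeta\in Q).$$
\end{theorem}

The classical proof enters the hull from infinity and crosses the projection of the curve one strand at a time. Each crossing adds at most one point to the fibers. We follow this plan for a polygon that approximates $\Gamma$ within $\eps$. The fibers are then only approximately finite, and each crossing costs a bounded number of logarithms of accuracy. Thus about $\log^*(1/\eps)$ crossings can be afforded. Theorem~\ref{example} shows that this loss really occurs.

We will use the following theorem of Bishop; see \cite[Chapter~11]{AW}.

\begin{theorem}\label{bishop}
Let $X\subset\C^n$ be compact, let $f$ be a polynomial, and let $U$ be a disc in $\C\sm f(X)$. If the fibers of $f|\what X$ over $U$ are finite, then $\what X\cap f^{-1}(U)$ is empty or is a purely one-dimensional analytic subvariety of $f^{-1}(U)$.
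\end{theorem}

Theorems~\ref{example}, \ref{thin}, and \ref{twodim} are proved in Sections 2, 3, and 4, respectively. Granting Theorem~\ref{twodim}, we can prove the main theorem now.

\medskip
\noindent{\bf Proof of Theorem~\ref{main}.}
By (\ref{cond}), $X$ has zero two-dimensional Hausdorff measure and $X\times X$ has Hausdorff dimension at most two. Let $p\in\what X\sm X$. For almost every choice of linear coordinates, $z_1(p)\notin z_1(X)$ and each of the maps $\pi_j=(z_1,z_j)$, $2\le j\le n$, is injective on $X$. The set $\pi_j(X)$ satisfies (\ref{cond}), and its hull contains $\pi_j(\what X)$.

If $X$ is an arc, this contradicts Theorem~\ref{twodim}, so $X$ is polynomially convex. On a compact set of zero two-dimensional measure the rational functions are dense in the continuous functions \cite[Corollary~1.6.8]{Sto}. Hence $\mathcal P(X)=\mathcal C(X)$ by the Oka--Weil theorem.

If $X$ is a simple closed curve, Theorem~\ref{twodim} shows that the fiber of the hull of $\pi_j(X)$ over any point outside $z_1(X)$ is a compact analytic subset of $\C$, and so is finite. The fibers of $z_1|\what X$ over these points are then finite as well. By Theorem~\ref{bishop}, $\what X$ is analytic near $p$.
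\qed

\section{Proof of the Existence Theorem~\ref{example}}

As in the constructions of Vitushkin and J\"oricke, we repeatedly replace a set by smaller sets whose hull contains it. The new feature is a way to thicken an analytic disc by rings of small balls whose scales decrease like a tower of exponentials.

Let $n_1$ be a large power of two and put $n_{k+1}=2^{n_k}$, so that $\log^*n_k\ge k$. Set
$$\rho_k=n_k^{-10},\qquad r_k=1-1/n_k,\qquad \sigma=n_1^{-6},$$
and let $B$ be the closed ball of radius $\sigma$ about the origin.

Starting at $1$, divide the unit circle in the $z$-axis into $n_1$ equal closed arcs, the \emph{arcs of level one}. Divide each arc $I$ of level $k$ into $n_{k+1}/n_k$ equal closed arcs. Discard the first, and call the others arcs of level $k+1$. Associate with $I$ the following closed balls in $\C^2$:
\begin{itemize}
\item[(i)] the $n_k^2$ balls of radius $\rho_k$ with centers $(r_k\zeta,0)$, where $\zeta\in I$ and $\zeta^{n_k^3}=-1$;
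\item[(ii)] the ball of radius $10/n_{k+1}$ centered at the midpoint of the discarded arc.
\end{itemize}
Let $F_I$ be the set of points that, for every $l>k$, lie in an arc of level $l$ contained in $I$. Make the same construction in the $w$-axis. Let $F$ be the union of all the sets $F_I$, and let $\mathcal B$ be the family of all the balls.

\begin{lemma}\label{thicken}
If a polynomial $P$ satisfies $|P|\le1$ on $F$ and on every ball of $\mathcal B$, then $|P|\le1$ on $B$.
\end{lemma}

\begin{proof}
A ball of type (ii) contains its discarded arc and all the balls that are missing from (i) because that arc was discarded. Hence $|P|\le1$ on the unit circle of the $z$-axis and, for each $k$, on all $n_k^3$ balls of radius $\rho_k$ with centers $(r_k\zeta,0)$, $\zeta^{n_k^3}=-1$.

Write $P=\sum p_j(z)w^j$. Then $|p_0|\le1$ on the unit disc. Fix $j\ge1$ and put $b=j^{-1}\log|p_j|$. By Cauchy's estimate, $b\le A_k:=\log(2/\rho_k)$ on the discs of radius $\rho_k/2$ about the points $r_k\zeta$. We claim that
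\begin{equation}\label{ring}
b\le A_k+1\quad\text{on }\{|z|\le r_k\}.
\end{equation}
This holds for large $k$, since $b$ is bounded above on the unit disc. Suppose it holds for $k+1$. Then $b\le8n_k$ on $\{|z|\le r_{k+1}\}$. The function
$$H(z)=\log\bigl|(z/r_k)^{n_k^3}+1\bigr|+\log(1/\rho_k)$$
is harmonic off the points $r_k\zeta$. It is nonnegative on the boundaries of the small discs, is at least $n_k^2/3$ on $\{|z|=r_{k+1}\}$, and is at most $11\log n_k$ on $\{|z|\le r_k\}$. By the maximum principle, $b-A_k\le24H/n_k$ on the part of $\{|z|\le r_{k+1}\}$ outside the small discs. Since $n_1$ is large, (\ref{ring}) follows for $k$, and so by downward induction for every $k$.

Taking $k=1$ and summing over $j$ gives $|P|\le2$ on
$$\{|z|\le1/2,\ |w|\le\rho_1/11\}.$$
The same applies to the powers of $P$, so in fact $|P|\le1$ on this set. Likewise $|P|\le1$ on the set obtained by interchanging $z$ and $w$. If $(z_0,w_0)\in B$, then $|z_0w_0|\le\rho_1/22$. The boundary of the variety $\{zw=z_0w_0\}$ in the bidisc of radius $1/2$ therefore lies in these two sets, and $|P(z_0,w_0)|\le1$.
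\end{proof}

\noindent{\bf The Cantor set.}
Let $U(z,w)=2^{-1/2}(z+w,z-w)$. To a ball in $\mathcal B$ with center $c$ and radius $\rho$ assign the similarity $S(x)=c+(\rho/\sigma)Ux$, which maps $B$ onto that ball. Denote its ratio by $|S|$. For the balls associated with arcs of level $k$ we have $|S|\le n_k^{-4}$, and consequently $\sum|S|\le1/2$.

Let $\Theta$ be the closed $1/10$-neighborhood of the two unit circles. Each set $S(\Theta)$ lies in $\Theta$ and within $2|S|$ of $c$. Its points are at distance between $0.6|S|$ and $0.9|S|$ from the axis that contains $c$. Unequal ratios differ by a factor of at least two, and balls of level $k$ with equal ratios have centers at least $n_k^{-3}$ apart. Therefore the sets $S(\Theta)$ are disjoint from one another and from $F$.

Let $X$ be the closure of the union of the sets $R(F)$, where $R$ runs over all compositions $S_1\cdots S_m$, $m\ge0$. Note that $\sum_R|R|\le2$. The sets $S(\Theta)$ accumulate only on $F$, so $X$ is the disjoint union of $F$ and the sets $S(X)$.

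The hull of $X$ contains $B$. Indeed, suppose $|P|\le1$ on $X$, and let $M_m$ be the supremum of $|P|$ on all the balls $S_1\cdots S_m(B)$. Lemma~\ref{thicken} gives $M_m\le\max(1,M_{m+1})$. These balls approach $X$ uniformly as $m\to\infty$, so $\limsup M_m\le1$. Hence $M_0\le1$.

\medskip
\noindent{\bf The arc.}
For an arc $I$ of level $k$, let $X_I$ be the union of $F_I$ and the sets $S(X)$ that come from balls associated with $I$ or with its subarcs. The sets $R(X)$ and $R(X_I)$ will be called \emph{cells}. Give $c=R(X)$ the size $s(c)=|R|$ and the level $k(c)=1$. Give $c=R(X_I)$ the size $s(c)=|R|/n_k$ and the level $k(c)=k$. Below, $C$ denotes various constants. A cell $c$ has diameter at most $Cs(c)$, and
\begin{equation}\label{sizes}
\sum_{k(c)=k}s(c)\le C\qquad\text{for each }k.
\end{equation}

Every cell is the disjoint union of finitely many smaller cells, which we order. For $X$ these are the $X_I$ of level one, taken around one circle and then around the other. For $X_I$ they are the copies of $X$ of type (i) in their order along $I$, then the copy of type (ii), and then the cells $X_{I'}$ of the next level in their order along $I$. Transport these orders by the maps $R$.

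Each cell now has a first and a last point. Within a cell $c$, join the last point of each subcell to the first point of the next by a segment, called a \emph{connector} of $c$. The connectors of $X_I$ comprise fewer than $n_k^2$ of length $O(n_k^{-3})$, two of length $O(1/n_k)$, and fewer than $n_{k+1}/n_k$ of length $O(1/n_{k+1})$. Thus the connectors of any cell $c$ have total length at most $Cs(c)$.

Allot to the connectors of $c$ the total time $s(c)/k(c)^2$, in proportion to their lengths. By (\ref{sizes}) the sum of all these times is finite. Arrange the time intervals in the order of the connectors, with no additional time between them. Each cell $c$ then corresponds to a closed interval of length at least $s(c)/k(c)^2$. The times that lie in no open connector interval correspond bijectively to decreasing sequences of cells, and hence to the points of $X$. This defines a map $\gamma$ of an interval onto the union of $X$ and the connectors.

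Given a small $\eps$, put $\kappa=1+\log^*(1/\eps)$. Form the polygonal path $\gamma_\eps$ by replacing $\gamma$ with a linear map on the interval of each maximal cell of size at most $\eps$. Then $|\gamma-\gamma_\eps|\le C\eps$, so $\gamma$ is continuous. These maximal cells, and the cells that contain them, have level at most $\kappa$. Hence $\gamma_\eps$ has speed at most $C\kappa^2$, and by (\ref{sizes}) it has length at most $C\kappa$. The bound on the length gives the required estimate for $L$. The bound on the speed, with $\eps=|t-t'|$, gives the required estimate for $|\gamma(t)-\gamma(t')|$.

It remains to make $\gamma$ injective. The estimates persist if each connector $[p,q]$ is replaced by a broken line $[p,v]\cup[v,q]$ with $|v-p|\le|q-p|$. They also show that $X$ has zero two-dimensional measure. So for almost every $v$ the broken line is simple, meets $X$ only at $p$ and $q$, and misses any finitely many broken lines chosen before. Choosing the vertices successively produces the arc $\lambda$. One more broken line of this kind closes it to a simple closed curve.
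\qed

\section{Proof of the Thinness Theorem~\ref{thin}}

Put $Z=\what X$. Rossi's local maximum principle \cite[Section~2.1]{Sto} states that for every compact $K\subset\C^2$ and every polynomial $P$,
\begin{equation}\label{rossi}
\max_{Z\cap K}|P|\le\max_{(Z\cap bK)\cup(X\cap K)}|P|.
\end{equation}

A bounded, relatively closed subset $W$ of $U\times\C$, with $U$ a plane domain, is an \emph{analytic multifunction} over $U$ if, for every closed disc $\Delta\subset U$ and every polynomial $P$, the maximum of $|P|$ on $W\cap(\Delta\times\C)$ is attained over $b\Delta$ whenever that set is nonempty. Finite unions of such sets are again analytic multifunctions. The fibers of $W$ are all empty or all nonempty; otherwise there would be a disc $\Delta$ with a nonempty fiber at its center and an empty one on its boundary, and a polynomial in $z$ would violate the definition. The basic fact, due to Wermer, Senichkin, and S\l odkowski (see \cite[Chapter~11]{AW} and \cite{Sl}), is that
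$$a_k(W,\zeta)=-\log D_k(W_\zeta)$$
is superharmonic in $\zeta$ or is identically $+\infty$.

All our fibers will have diameter at most one. Then $a_k\ge0$, and $a_k$ increases with $k$ and decreases when $W$ is enlarged. By (\ref{rossi}), $Z$ is an analytic multifunction over every domain that misses $z(X)$. We abbreviate $a_k(Z,\cdot)$ to $a_k$.

We need an explicit form of the theorems of F. and M. Riesz and of Lavrentiev on harmonic measure \cite{Po}.

\begin{lemma}\label{harm}
Let $\Omega$ be a Jordan domain of diameter at most $3$ with rectifiable boundary. Suppose that $\Omega$ is star-shaped with respect to every point of the open disc of radius $\delta\le1$ about $\zeta$. Then a compact set $E\subset b\Omega$ of length $|E|$ has harmonic measure at $\zeta$ at least $(\delta|E|/200)^{11/\delta}$.
\end{lemma}

\begin{proof}
Take $\zeta=0$. Let $\varphi$ map the unit disc conformally onto $\Omega$ with $\varphi(0)=0$, and put $f(u)=u\varphi'(u)/\varphi(u)$. Then $f(0)=1$ and $\Re f>0$. At almost every boundary point, $u\varphi'(u)$ is an outer normal, and the disc of radius $\delta$ lies on the inner side of the tangent line. Hence $|\arg f|\le\pi/2-\delta/3$ on the circle, and therefore in the disc.

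With $p=1+\delta/10$ it follows that $\Re f^p\ge(\delta/10)|f|^p$. So the mean of $|f|^p$ on the circle is at most $10/\delta$. If $\omega$ is the harmonic measure of $E$, H\"older's inequality gives
$$|E|\le3\int_{\varphi^{-1}(E)}|f|\le\frac{60\pi}{\delta}\,\omega^{1-1/p},$$
and $1-1/p\ge\delta/11$.
\end{proof}

\noindent{\bf The approximating polygon.}
Write $z=x+iy$. Enlarge $\Gamma$ by the \emph{wall} $\{(1+iy,0):|y|\le1\}$ and a segment joining the wall to $\Gamma$. This preserves (\ref{cond}).

Given a small $\eps$, cover $\Gamma$ by the least possible number of closed balls of radius $\eps$. Since $\Gamma$ is connected, their centers can be joined into a tree by segments of length at most $2\eps$. Attach the wall to this tree by a segment of length at most $\eps$. We obtain a connected union $G$ of finitely many segments, of total length $\ell\le2L(\Gamma,\eps)+3$. Every point of $X$ is within $\eps$ of $G$, and every point of $G$ is within $2\eps$ of $\Gamma$.

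Fix a positive integer $N$. Call a height $y$ \emph{good} if, for every $r>0$, the parts of these segments in the slab $\{|\Im z-y|\le r\}$ have total length at most $Nr$. By the Hardy--Littlewood maximal inequality, the heights that are not good have measure at most $C\ell/N$. In this section $C$ and $c$ are absolute positive constants. A good height $y$ has two properties.
\begin{itemize}
\item[(a)] The line $\{\Im z=y\}$ meets $z(G)$ in at most $N$ points.
\item[(b)] For $\eps\le r\le1/100$ there are at most $4N$ points of $G$ such that the balls of radius $2r$ about them cover $G\cap\{|\Im z-y|\le3r\}$, and the balls of radius $3r$ about them cover $X\cap\{|\Im z-y|\le2r\}$.
\end{itemize}
For (a), let $r\to0$. For (b), take a maximal $2r$-separated subset of $G\cap\{|\Im z-y|\le3r\}$. The open balls of radius $r$ about its points are disjoint, and since $G$ is connected, each contains length at least $r$ of $G$.

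Squares will be closed, with sides parallel to the axes. For a square or an interval $Q$, we write $3Q$ for the concentric one that is three times as large. Let $Q$ be a square of side $1/T$ whose center has abscissa $x_0\ge-1$ and whose interval of heights $J$ lies in $[-1/2,1/2]$. Call $Q$ a \emph{$(T,j)$-square} if $3Q$ misses $z(G)$ and there is a set $E\subset J$ of good heights, with $|E|\ge T^{-2}$, such that for $y\in E$ the ray $\{x+iy:x\ge x_0\}$ meets $z(G)$ in at most $j$ points.

\begin{lemma}\label{cross}
There is an absolute constant $T_0$ with the following property. If $T\ge\max(T_0,N,\ell)$ and $\eps\le1/\exp_{3j+3}(T)$, then $a_{2+4Nj}\ge T$ on every $(T,j)$-square.
\end{lemma}

\begin{proof}
If $Q$ is to the right of the wall, the fibers over it are empty and there is nothing to prove. This covers the case $j=0$. Suppose now that $x_0<1$ and $j\ge1$, and that the lemma holds for $j-1$. Put
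$$k=2+4Nj,\quad \Lambda=T^4,\quad \delta=T^{-6},\quad T'=\exp_3(T),\quad r=1/T'.$$

\emph{Step 1: the first strand.} For $y\in3J$ let $g(y)$ be the least $x>x_0$ with $x+iy\in z(G)$. For $x_0<t<1$ the set $S_t=\{y\in3J:g(y)\le t\}$ is a finite union of closed intervals.

Let $I$ be a component of $S_t$ that contains no end point of $3J$, and let $I'$ be a slightly larger interval. The rectangle $[x_0,t]\times I'$ meets $z(G)$, but its left side, top, and bottom do not. Since $z(G)$ is connected and contains the wall, it meets the right side, at a height in $I$. Thus $S_t$ has at most $\nu(t)+2$ components, where $\nu(t)$ is the number of points of $z(G)$ with abscissa $t$.

Let $\beta$ be the integral over $t$ of the counting measures on the end points of these components. Since $\int\nu\le\ell$, the mass of $\beta$ is at most $2\ell+8$. Also $|g(y)-g(y')|\le\beta([y,y'])$ for $y<y'$. By the maximal inequality there is a set $E_1\subset E$, with $|E_1|\ge T^{-2}/2$, such that
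\begin{equation}\label{lip}
|g(y)-g(y')|\le\Lambda|y-y'|\qquad(y\in E_1,\ y'\in3J).
\end{equation}

Choose an interval $J_1\subset J$ of length $\delta$ with $|E_1\cap J_1|\ge\delta/(4T)$. Divide $J_1$, apart from a remainder shorter than $r$, into intervals $J'$ of length $r$. Call $J'$ \emph{rich} if $|E_1\cap J'|\ge r^2$. The part of $E_1\cap J_1$ that lies in no rich interval has measure at most $2r$. So there is a compact set $E_2\subset E_1$, covered by the rich intervals, with $|E_2|\ge T^{-8}$.

\emph{Step 2: crossing the strand.} Let $J'$ be rich and fix $y'\in E_1\cap J'$. Consider a row of $12N+1$ adjacent squares of side $3r$, with heights $3J'$, that begins at the abscissa $g(y')+(\Lambda+1)r$. By (b), one of them, say $3Q'$, misses $z(G)$. By (\ref{lip}) it lies to the right of $g(y)$ for every $y\in E_1\cap J'$. Hence $Q'$ is a $(T',j-1)$-square, and by the inductive hypothesis $a_{k-4N}\ge T'$ on $Q'$.

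Let $R$ be the interior of the rectangle $\{|x-g(y')|\le3\Lambda r\}\times3J'$. By (b), the part of $X$ over $R$ lies in $R\times A$, where $A$ is a union of at most $4N$ closed discs of radius $3r$. Put
$$W=\bigl(Z\cap(R\times\C)\bigr)\cup(R\times A).$$
This is an analytic multifunction over all of $R$. Indeed, when (\ref{rossi}) is applied over a disc in $R$, the contribution of $X$ is dominated by that of $R\times A$, which obeys the maximum principle.

Among any $k$ points of $W_\zeta$, either $k-4N$ lie in $Z_\zeta$ or two lie in the same disc of $A$. Consequently
$$a_k(W,\zeta)\ge\min\bigl(T',\log(1/(6r))\bigr)=\log(T'/6)\qquad(\zeta\in Q').$$
The rectangle $R'=\{|x-g(y')|\le2\Lambda r\}\times J'$ contains $Q'$ and is at distance $r$ from $bR$. The mean value inequality, applied along a chain of $C\Lambda$ discs, gives $a_k(W,\cdot)\ge e^{-C\Lambda}\log(T'/6)$ on $R'$. Since $a_k\ge a_k(W,\cdot)$, we conclude that
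\begin{equation}\label{edge}
a_k(g(y)-r+iy)\ge\exp(e^T/2)\qquad(y\in E_2).
\end{equation}

\emph{Step 3: returning to $Q$.} Define
$$\tilde g(y)=\max\Bigl(x_0+1/T,\ \max_{y'\in E_2}\bigl(g(y')-\Lambda|y-y'|\bigr)\Bigr).$$
This function is $\Lambda$-Lipschitz. By (\ref{lip}), it is at most $g$ on $3J$ and equals $g$ on $E_2$. Let $y_1$ be the midpoint of $J_1$, and put
$$\Omega=\{x+iy:\ |y-y_1|<\delta,\ \ x_0-\delta<x<\tilde g(y)-r\}.$$
The distance from $\ol\Omega$ to $z(G)$ is at least $r/(2\Lambda)>\eps$. So $a_k$ is superharmonic, or identically infinite, near $\ol\Omega$.

The domain $\Omega$ is star-shaped with respect to every point of the open disc of radius $\delta$ about $x_0+iy_1$. For a segment from such a point to a point of $\Omega$ either stays in the rectangle where $x<x_0+1/T-r$, or has slope less than $1/\Lambda$ in absolute value.

The points in (\ref{edge}) form a compact subset of $b\Omega$ of length at least $T^{-8}$. By Lemma~\ref{harm}, its harmonic measure is at least $\exp(-T^7)$ throughout the disc of radius $\delta/2$ about $x_0+iy_1$. Thus $a_k\ge\exp(e^T/2-T^7)$ on this disc. The harmonic measure of the disc, relative to the concentric double of $Q$, is at least $c/\log T$ on $Q$. Hence $a_k\ge T$ on $Q$, provided that $T_0$ is large.
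\end{proof}

We can now finish the proof of Theorem~\ref{thin}. Let $\eps$ tend to zero through a sequence along which the quotient in (\ref{cond}) tends to zero. Put
$$N=\lfloor\tfrac14\log^*(1/\eps)\rfloor,\qquad T=\exp(N^3),\qquad k=2+4N^2.$$
Then $\ell/N\to0$, and $\eps\le1/\exp_{3N+3}(T)$ for small $\eps$.

The set $z(\Gamma)$ has zero area. So every nonempty open set contains a square $Q_0$ with $3Q_0\cap z(\Gamma)=\emptyset$. We may assume that $Q_0\subset[-1/2,1/2]^2$, since otherwise the open set contains a square over which the fibers are empty. For small $\eps$ at least half of the heights in $Q_0$ are good, so by (a), $Q_0$ contains a $(T,N)$-square. By Lemma~\ref{cross}, $a_k\ge T$ on that square. Using harmonic measure once more, we get $a_k\ge cT/\log T\ge\exp(k^{4/3})$ on $Q_0$.
\qed

\section{Proof of the Polynomial Convexity Theorem~\ref{twodim}}

After a dilation we may assume that Theorem~\ref{thin} applies in every system of unitary coordinates. We continue to write $Z=\what X$. The following form of Cartan's estimate is standard; it follows from the Riesz decomposition and \cite[Lecture~11]{Le}.

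\begin{lemma}\label{cartan}
Let $U'$ be a closed disc in an open disc $U$, and let $\delta>0$. There is a constant $C\ge1$ such that every superharmonic function $a\ge0$ on $U$ satisfies $a\le C\min_{U'}a$ on $U'$, outside a union of discs the sum of whose radii is less than $\delta$.
\end{lemma}

For an analytic multifunction $W$ over $U$, put $\alpha_k(W)=\min_{U'}a_k(W,\cdot)$. Theorem~\ref{thin} and Lemma~\ref{cartan} show that if $W\subset Z$, then
\begin{equation}\label{fast}
k^{-1}\log\alpha_k(W)\to\infty\quad\text{as }k=k_l\to\infty.
\end{equation}

Call a direction in $\C^2$ \emph{admissible} if no complex line in that direction contains a nondegenerate continuum lying in $Z\sm X$.

\begin{lemma}\label{light}
Almost every direction is admissible.
\end{lemma}

\begin{proof}
Since $X$ has zero two-dimensional measure, almost every complex line through a point outside $X$ misses $X$. Hence $Z\sm X$ is covered by the relative interiors of countably many sets $Z\cap z^{-1}(U')$, where $z$ is a unitary coordinate and $U'$ is a closed disc in an open disc $U\subset\C\sm z(X)$.

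Fix one of these sets and a number $M$. Consider the lines $w=uz+v$, with $|u|\le M$, that lie in $Z$ over some continuum in $U'$ of diameter at least $1/M$. It suffices to show that their slopes $u$ form a null set. These lines are uniformly bounded over $U$. Multiplying $w$ by a small constant, which preserves (\ref{fast}), we may assume that all the fibers below have diameter at most one.

Suppose that $k$ of the lines have slopes at mutual distances at least $1/k$. Let $W_0$ be the part of $Z$ over $U$, and obtain $W_1,\dots,W_k$ by adjoining the lines one at a time. The sets $W_{i-1}$ and $W_i$ agree over a continuum of diameter at least $1/M$. Such a continuum cannot be covered by discs whose radii have sum less than $1/(4M)$. Lemma~\ref{cartan} therefore gives $\alpha_k(W_{i-1})\le C\alpha_k(W_i)$, with $C$ independent of $k$ and $i$.

On the other hand, some point of $U'$ is at distance at least $c/k$ from the projections of all the crossings of the $k$ lines, with $c>0$ independent of $k$. Hence $\alpha_k(W_k)\le k^2\log(k^2/c)$, and so
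$$\alpha_k(W_0)\le C^kk^2\log(k^2/c).$$
For large $k=k_l$ this contradicts (\ref{fast}). For these $k$ the set of slopes is thus covered by $k$ discs of radius $1/k$, and it has measure zero.
\end{proof}

The next lemma is a version of Stolzenberg's generalized argument principle \cite{St1}. We do not yet know that $Z$ has any analytic structure, so we count clusters of points in place of the sheets of a variety.

\begin{lemma}\label{argument}
Suppose that the direction of the lines $\{z=\mathrm{const}\}$ is admissible. Let $h$ be a continuous function on $Z$ that has a zero, but has none on $X$. Assume that near each zero, $h$ is a positive integral power of $z-\zeta_0$ times a continuous zero-free function. Then $h|X$ has no continuous logarithm.
\end{lemma}

\begin{proof}
For simplicity of notation take $\zeta_0=0$, and suppose that there is a logarithm. Multiplying $h$ by the exponential of a continuous function, we may assume that $h=1$ on a relatively open set $V\supset X$.

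\emph{Boxes.} Let $p\in Z\sm V$. The fiber of $Z$ through $p$ is totally disconnected near $p$. Hence there are a small open disc $U$ centered at $z(p)$ and a small Jordan domain $D$ containing $w(p)$ such that $\ol U\times\ol D$ misses $X$ and $\ol U\times bD$ misses $Z$. By (\ref{rossi}), $W=Z\cap(U\times D)$ is an analytic multifunction over $U$, and its fibers are nonempty. We can arrange that $h=z^de^{g}$ on $\ol W$, with $g$ continuous and $d\ge0$ an integer.

Let $U'$ and $U''$ be the concentric closed discs with one half and one quarter of the radius of $U$. Choose finitely many such boxes, indexed by $i=1,\dots,m$, so that the sets $U_i''\times D_i$ cover $Z\sm V$ and the first is centered at a zero of $h$. Thus $d_1>0$. Fix $\rho$ less than one tenth of each of the radii of the $U_i$. Let $C$ be a constant for which Lemma~\ref{cartan} holds for all the pairs $(U_i,U_i')$ with $\delta=\rho/(10m)$.

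\emph{A gap between scales.} Let $k=k_l$ be large. Of the $mk+1$ intervals
$$\bigl(k(4C)^s,\,k(4C)^{s+1}\bigr],\qquad s=0,\dots,mk,$$
one contains none of the numbers $\alpha_j(W_i)$ with $j\le k$ and $i\le m$. Call it $(T,4CT]$. We have $\alpha_1(W_i)=0$, and by (\ref{fast}), $\alpha_k(W_i)>4CT$. So for each $i$ there is an index $j=j(i)<k$ with
$$\alpha_j(W_i)\le T,\qquad \alpha_{j+1}(W_i)>4CT.$$

Choose a square grid of mesh $\rho$ whose lines miss the origin and the exceptional discs of the $m$ functions $a_{j(i)}(W_i,\cdot)$. Over a point $\zeta\in U_i'$ on a grid line, the fiber of $W_i$ satisfies $D_j\ge e^{-CT}$ and $D_{j+1}\le e^{-4CT}$. Let $w_1,\dots,w_j$ be points that realize $D_j$. Their mutual distances are at least $e^{-CT}$. If $w$ is in the fiber and $w_a$ is the nearest of these points, then $|w-w_b|\ge|w_a-w_b|/2$ for all $b$, and so
$$D_{j+1}\ge2^{-j}|w-w_a|\,D_j^2.$$
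Hence $|w-w_a|\le2^je^{-2CT}$.

Put $\eta=e^{-CT}/4$, and recall that $T\ge k>j$. For large $k$, each of these fibers is thus divided into \emph{clusters} of diameter less than $\eta$, whose mutual distances exceed $2\eta$. We take $k$ so large that, for every $i$, the distance from $w(W_i)$ to $bD_i$ exceeds $\eta$ and $g_i$ varies by less than $1$ on each cluster. The cluster of a point then consists of all the points in its fiber of $Z$ at distance less than $\eta$ from it. In particular it does not depend on the box.

The clusters of $W_i$ form a finite covering space of the part of the grid in $U_i'$. To see this, take the $\eta/4$-neighborhoods of the clusters over $\zeta$. All nearby fibers of $W_i$ lie in their union. By (\ref{rossi}), the part of $W_i$ in any one of these neighborhoods is an analytic multifunction near $\zeta$, so it meets every nearby fiber. By the bounds on diameters and distances, it meets each such fiber over the grid in exactly one cluster.

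\emph{The count.} Mark one point in each cluster over a vertex of the grid. A \emph{sheet} over an edge $\tau\subset U_i'$ is the union of a continuous family of clusters of $W_i$ over $\tau$. Two sheets over $\tau$ that meet are equal, even if they come from different boxes. Orient $\tau$, let $p$ and $p'$ be the marked points of the initial and final clusters of a sheet $s$, and put
$$\Delta(s)=d_i\int_\tau\frac{dz}z+g_i(p')-g_i(p).$$
This is the increment of the logarithm $d_i\log z+g_i$ of $h$ along $s$. The logarithms that come from two boxes differ by a continuous $2\pi i\Z$-valued function that is constant on each cluster, and hence is constant on $s$. So $\Delta(s)$ is independent of the box. For the same reason $\Delta(s)=0$ if $s\subset V$.

For a square $Q$ of the grid, let $\Sigma(Q)$ be the sum of $\Delta(s)$ over the distinct sheets above the four positively oriented edges of $Q$. Every edge belongs to two squares, with opposite orientations. Therefore $\sum_Q\Sigma(Q)=0$.

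Now fix $Q$. A sheet above an edge of $Q$ that is not contained in $V$ meets some $U_i''\times D_i$. It then belongs to $W_i$, and $Q\subset U_i'$. The sheets that belong to boxes with $Q\subset U_i'$ fit together into disjoint cycles, each lying in one $W_i$. A cycle that covers $bQ$ with degree $q\ge1$ contributes $qd_i\int_{bQ}dz/z$ to $\Sigma(Q)$. Thus $\Sigma(Q)=0$ unless $Q$ contains the origin. For the square that does contain the origin, $\Sigma(Q)/2\pi i$ is a sum of nonnegative integers, and the terms from $W_1$ are positive. This is a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{twodim}.}
Suppose that $p\in Z\sm X$. By Lemma~\ref{light} we can choose unitary coordinates so that the direction of the lines $\{z=\mathrm{const}\}$ is admissible and $z(p)\notin z(X)$. Recall that $\check H^1(X;\Z)$ is the group of zero-free continuous functions on $X$ modulo exponentials. If it is trivial, then Lemma~\ref{argument} with $h=z-z(p)$ gives a contradiction. This proves the first assertion.

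Suppose now that $\check H^1(X;\Z)=\Z$, and write $[h]$ for the class of $h|X$. Let $\zeta_0\notin z(X)$, and suppose that the fiber of $Z$ over $\zeta_0$ has at least $q\ge1$ points. The fiber is totally disconnected, so it is the disjoint union of nonempty compact sets $K_1,\dots,K_q$.

Because $Z$ is polynomially convex in $\C^2$, we have $\check H^2(Z;\Z)=0$. This follows by Alexander duality from the vanishing of $H_1(\C^2\sm Z;\Z)$, for which see \cite{Fo}. So every complex line bundle on $Z$ is trivial. Apply this to the bundle with transition function $z-\zeta_0$ between $Z\sm K_i$ and a small neighborhood of $K_i$. We obtain a continuous function $h_i$ on $Z$ that vanishes exactly on $K_i$ and, near $K_i$, is $z-\zeta_0$ times a zero-free function. After multiplying $h_q$ by a zero-free function we have $h_1\cdots h_q=z-\zeta_0$.

By Lemma~\ref{argument}, no nontrivial product of nonnegative powers of the $h_i$ has class zero. The integers $[h_i]$ are therefore nonzero and all of the same sign. Their sum is $[z-\zeta_0]$, so $q\le|[z-\zeta_0]|$. Thus all the fibers of $Z$ over $\C\sm z(X)$ are finite, and Theorem~\ref{bishop} shows that $Z$ is a purely one-dimensional variety near $p$.
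\qed

\end{document}
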